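\documentclass[12pt,leqno]{amsart}
\usepackage[a4paper,margin=84pt]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\inner}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\GC}{GC}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\diam}{diam}
\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
\newtheorem{fact}[Def]{Fact}
\newtheorem{Rem}[Def]{Remark}
\theoremstyle{plain}
\newtheorem{Thm}[Def]{Theorem}
\newtheorem{Lem}[Def]{Lemma}
\newtheorem{Prop}[Def]{Proposition}
\newtheorem{Cor}[Def]{Corollary}
\numberwithin{equation}{section}
\title{Crystallization into Discrete Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the ground states of Brenner-like interatomic potentials in the $3$-dimensional Euclidean space are discrete surfaces: all but $O(n^{7/8})$ of their $n$ atoms lie in patches of graphene. This holds although space-filling crystals, such as the $K_4$ lattice, have exactly the same energy per atom as graphene. The proof rests on an inequality, with sharp exponent, which produces hexagonal faces in a nearly harmonic and nearly conformal $3$-valent graph. We also show that such graphs, with bounded area and no assumption on their topology, have integral varifolds as continuum limits, and minimal ones when the graphs are harmonic.
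\end{abstract}

\maketitle

\section{Introduction}

This paper asks when a graph in space is a surface, and why atoms arrange themselves into such graphs. Kotani, Naito and Omori \cite{KNO} regard a $3$-valent graph in $\R^3$, the usual picture of an $sp^2$ carbon network, as a discrete surface, and they define its curvatures without using faces. They show that it is minimal if the three edges at each vertex sum to zero (\emph{harmonic}) and have equal length (\emph{conformal}). These local conditions do not make a graph two-dimensional. The $K_4$ lattice \cite{Sunada} satisfies both, yet it fills space and has no cycle shorter than ten. The subsequent work on continuum limits \cite{KNT,KN} starts from graphs whose faces are prescribed.

The same lattice is the obstacle in the crystallization problem for carbon (see \cite{BL} for a survey). The standard potentials \cite{Tersoff,Brenner} see only the nearest neighbors of an atom. For atoms confined to a plane, potentials of this kind are known to produce the hexagonal lattice \cite{EL,MS,FES}. In $\R^3$, Mainini and Stefanelli \cite{MS} showed that large ground states are not planar, and Friedrich and Stefanelli \cite{FS} classified the optimal deformations of a given hexagonal lattice. As far as we know, it has not been shown that atoms moving freely in $\R^3$ form a two-dimensional material at all. The three-dimensional theorem of Flatley and Theil \cite{FT} selects a lattice by its energy per atom. Here this is impossible, because graphene and the $K_4$ lattice have the same energy per atom.

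Our main result (Theorem \ref{Thm:main}) settles this question for all nearest-neighbor energies which are minimized, nondegenerately, by three coplanar bonds at $120^\circ$. The class includes the three-dimensional version of the Brenner-like potentials (Proposition \ref{Prop:potential}). In a ground state of $n$ atoms, all but $O(n^{1/6})$ atoms have exactly three bonds, and all but $O(n^{7/8})$ lie in a nearly flat patch of the hexagonal lattice of any given radius.

The proof has two parts. In Section \ref{sec:faces} we bound the twisting of an arbitrary finite graph by its failure to be harmonic (Theorem \ref{Thm:twist}), and deduce that hexagonal faces exist (Theorem \ref{Thm:faces}). The tool is Serre's determinant inequality \cite{Serre}, which he applied to graphs of particle trajectories in \cite{Serre2}. It follows that every configuration whose energy exceeds the bulk value by $o(n^{1/3})$ is almost everywhere graphene. In Section \ref{sec:examples} we realize the Goldberg-Coxeter subdivisions of the dodecahedron with excess energy $O(n^{1/6})$, using the elastic ridges of Witten and Li \cite{WL} and Conti and Maggi \cite{CM}. The two parts are combined in Section \ref{sec:crystal}. In Section \ref{sec:limit} we use the faces to find the continuum limit of an arbitrary sequence of nearly conformal graphs with bounded area and mean curvature (Theorem \ref{Thm:limit}). For harmonic graphs it is a minimal surface, possibly singular, with integer multiplicity.

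We stress that no faces, no bound on the genus and no reference lattice are assumed, and that the energy need not contain a torsion term. The surface is selected only because the cluster is finite.

\section{Classical facts on stresses and varifolds}
\label{sec:facts}

We collect the results which are used without proof.

\begin{fact}[Serre {\cite[Theorem 2.3]{Serre}}]\label{Fact:Serre}
Let $A$ be a smooth, compactly supported field of positive semidefinite symmetric $d\times d$ matrices on $\R^d$, $d\geq2$, and let $\Div A$ be its row-wise divergence. Then
\[
\int(\det A)^{\frac1{d-1}}\leq\frac{1}{d\,|\mathbb S^{d-1}|^{\frac1{d-1}}}\Bigl(\int|\Div A|\Bigr)^{\frac d{d-1}}.
\]
For $d=2$ the constant is $1/(4\pi)$.
\end{fact}

\begin{fact}\label{Fact:Minkowski}
For positive semidefinite symmetric $d\times d$ matrices $A_i$,
\[
\Bigl(\det\sum A_i\Bigr)^{\frac1{d-1}}\geq\sum(\det A_i)^{\frac1{d-1}}.
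\]
\end{fact}

This is Minkowski's determinant inequality raised to the power $d/(d-1)$.

A \emph{varifold} $V$ in an open set $\Omega\subseteq\R^3$ is a Radon measure on pairs $(x,P)$, where $x\in\Omega$ and $P$ is a plane, identified with the orthogonal projection onto it. Its \emph{weight} $\mu$ is its image in $\Omega$, and its \emph{first variation} is $\delta V(\varphi)=\int\operatorname{tr}(P\,D\varphi(x))\,dV$. It is \emph{rectifiable} if it is the area measure of a rectifiable set with its tangent planes, multiplied by a function $\theta>0$. It is \emph{integral} if moreover $\theta$ is integer-valued, and \emph{stationary} if $\delta V=0$.

\begin{fact}[Allard {\cite[5.5 and 8.1]{Allard}}]\label{Fact:Allard}
If $\delta V$ is a Radon measure and $\limsup_{r\to0}r^{-2}\mu(B_r(x))>0$ for $\mu$-almost every $x$, then $V$ is rectifiable. In that case, at $\mu$-almost every $x$, the blow-ups of $V$ converge to a plane with multiplicity $\theta(x)$. The support of a stationary integral varifold has a relatively open dense subset which is a smooth minimal surface.
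\end{fact}

\section{Faces of graphs in $\R^3$}
\label{sec:faces}

\subsection{Definitions}
Let $X$ be a graph with vertices in Euclidean space and straight edges. We write $E_x$ for the set of edge vectors $y-x$ at a vertex $x$, and
\[
\Delta x:=\sum_{e\in E_x}e .
\]
A \emph{$d$-path} $\gamma$ is a path of $d$ distinct edges; we fix one direction on each. In $\R^d$ we denote by $\det\gamma$ the determinant of its edge vectors.

\begin{Def}
Let $\kappa\geq1$. A graph in $\R^3$ is a \emph{$\kappa$-graph} if its degrees are at most $3$, its edges have length at most $\kappa$, and distinct vertices are at distance at least $1/\kappa$. The \emph{defect} of a vertex of degree $3$ is
\[
\delta(x):=|\Delta x|+\max_{e,e'\in E_x}\bigl||e|-|e'|\bigr|,
\]
and we set $\delta(x):=1$ at the other vertices.
\end{Def}

Thus $\delta\equiv0$ is the harmonic and conformal condition of \cite[Theorem 3.17]{KNO}. In this section $C$ and $c$ denote positive constants which depend only on $\kappa$. An \emph{ideal star} is a set of three nonzero vectors of equal length with sum zero. It is planar, with angles $120^\circ$.

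\begin{Def}
Let $R\geq1$ be an integer and $\eta>0$. A vertex $x$ is \emph{$(R,\eta)$-hexagonal} if there is a regular hexagonal lattice $\mathcal H$ in a plane of $\R^3$ with the following properties.
\begin{enumerate}
\item[(i)] $x$ is a vertex of $\mathcal H$, and the edges of $\mathcal H$ have the length of an edge at $x$.
\item[(ii)] The subgraphs of $X$ and of $\mathcal H$ induced on the combinatorial balls of radius $R$ about $x$ are isomorphic, by a map which fixes $x$ and moves each vertex by at most $\eta$.
\end{enumerate}
\end{Def}

\begin{Lem}\label{Lem:star}
There is $s_0=s_0(\kappa)\in(0,1)$ such that the following hold in a $\kappa$-graph, for $s\leq s_0$.
\begin{enumerate}
\item[(i)] If $\delta(x)\leq s$ and $e\in E_x$, then $E_x$ is within $Cs$ of an ideal star containing $e$.
\item[(ii)] If $\delta(x),\delta(y)\leq s$, and $|\det\gamma|\leq s$ for a $3$-path $\gamma$ with middle edge $xy$, then $E_y$ is within $Cs$ of $-E_x$.
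\end{enumerate}
\end{Lem}

\begin{proof}
Let $E_x=\{e_1,e_2,e_3\}$ with $e_1=e$. The lengths $|e_2|$ and $|e_1+e_2|$ are both $|e|+O(s)$. So $e_2$ is within $O(s)$ of a vector of length $|e|$ at angle $120^\circ$ from $e$. Since $e_3=-e_1-e_2+O(s)$, (i) follows.

For (ii), put $e=y-x$ and take ideal stars for $x$ and $y$ which contain $e$ and $-e$. If $\psi\in[0,\pi/2]$ is the angle between their planes, then $|\det\gamma|=\frac34|e|^3\sin\psi+O(s)$. Hence $\psi=O(s)$. A rotation by $\psi$ about $e$ carries the negative of the first star to the second.
\end{proof}

\subsection{An inequality for the twist}
Put a tension $|e|$ in each edge. The resulting stress is in equilibrium except for the forces $\Delta x$. It has full rank near a path which leaves a plane, so Fact \ref{Fact:Serre} controls such paths.

\begin{Thm}\label{Thm:twist}
Let $d\in\{2,3\}$. Let a finite graph with degrees at most $3$ be mapped to $\R^d$, not necessarily injectively, with edges of length at most $\kappa$. Then
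\[
\sum_{d\text{-paths }\gamma}|\det\gamma|^{\frac2{d-1}}\leq C\Bigl(\sum_x|\Delta x|\Bigr)^{\frac d{d-1}}.
\]
\end{Thm}

\begin{proof}
Fix a smooth compactly supported function $m\geq0$ which equals $1$ on the ball of radius $3\kappa+1$. Orient each edge $e$ arbitrarily, with origin $o(e)$, and set
\[
A(z):=\sum_e e\otimes e\int_0^1m(z-o(e)-te)\,dt .
\]
Since $\inner{e}{\nabla m(z-o(e)-te)}=-\frac{d}{dt}m(z-o(e)-te)$, we have
\begin{equation}\label{Eq:div}
\Div A(z)=\sum_e\bigl(m(z-o(e))-m(z-o(e)-e)\bigr)\,e=\sum_x m(z-x)\,\Delta x .
\end{equation}
Hence $\int|\Div A|\leq C\sum|\Delta x|$.

Let $\mathcal P(z)$ be the set of $d$-paths which start within distance $1$ of $z$. An edge lies on at most $12$ paths, so
\[
A(z)\geq\frac1{12}\sum_{\gamma\in\mathcal P(z)}\ \sum_{e\in\gamma}e\otimes e .
\]
The inner sum has determinant $(\det\gamma)^2$. Fact \ref{Fact:Minkowski} gives
\[
(\det A(z))^{\frac1{d-1}}\geq c\sum_{\gamma\in\mathcal P(z)}|\det\gamma|^{\frac2{d-1}}.
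\]
Integrate in $z$ and apply Fact \ref{Fact:Serre}.
\end{proof}

The planar case gives an isoperimetric inequality.

\begin{Cor}\label{Cor:iso}
In a finite $\kappa$-graph, the number of vertices with $\delta(x)\leq s_0$ is at most $C(\sum|\Delta x|)^2$.
\end{Cor}

\begin{proof}
We may take $s_0$ so small that two edges $e,e'$ at such a vertex satisfy $|e\times e'|^2\geq c$. Apply Theorem \ref{Thm:twist} to the projections onto the three coordinate planes, and add.
\end{proof}

\subsection{Construction of faces}

\begin{Thm}\label{Thm:faces}
Let $X$ be a finite $\kappa$-graph, $R\geq1$ and $0<\eta\leq1/(10\kappa)$. The number of vertices which are not $(R,\eta)$-hexagonal is at most
\[
\frac{CR^5}{\eta}\Bigl\{\sum_x\delta(x)+\Bigl(\sum_x|\Delta x|\Bigr)^{3/2}\Bigr\}.
\]
\end{Thm}

\begin{proof}
Put $s=c_1\eta/R^2$, with $c_1=c_1(\kappa)$ small. \emph{Mark} a vertex if its defect exceeds $s$, or if it lies on a $3$-path with $|\det\gamma|>s$. By Theorem \ref{Thm:twist}, the number of marked vertices is at most $C/s$ times the expression in braces. At most $CR^3$ vertices lie within combinatorial distance $R+1$ of a given one, because the vertices are separated. It therefore suffices to show that $x$ is $(R,\eta)$-hexagonal if its ball $B$ of radius $R+1$ contains no marked vertex.

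Let $\Sigma$ be an ideal star for $x$ given by Lemma \ref{Lem:star} (i), and let $\mathcal H$ be the hexagonal lattice with star $\Sigma$ at $x$. Let $y\in B$ be at combinatorial distance $j$ from $x$. Applying Lemma \ref{Lem:star} (ii) along a shortest path, we see that $E_y$ is within $C(j+1)s$ of $(-1)^j\Sigma$. Summing the edges of the path, we see that $y$ is within $C(j+1)^2s\leq\eta$ of a vertex $\pi(y)$ of $\mathcal H$ whose star is $(-1)^j\Sigma$.

Distinct vertices of $X$, and distinct vertices of $\mathcal H$, are at distance at least $10\eta$. Hence $\pi(y)$ is unique and $\pi$ is injective on $B$. For $j\leq R$, each of the three neighbors of $y$ is within $2\eta$ of a neighbor of $\pi(y)$, so $\pi$ maps the neighbors of $y$ onto those of $\pi(y)$. Paths of length at most $R$ from $x$ can therefore be lifted from $\mathcal H$ to $X$. Thus $\pi$ is a bijection between the balls of radius $R$. By injectivity it preserves adjacency in both directions.
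\end{proof}

\begin{Cor}\label{Cor:surface}
Attach a disc to each $6$-cycle of $X$ which passes through a $(6,1/(10\kappa))$-hexagonal vertex. These discs form a surface with boundary, and all such vertices lie in its interior.
\end{Cor}

\begin{proof}
Let $y$ lie on a $6$-cycle through such a vertex $x$. Every $6$-cycle through $y$ is contained in the ball of radius $6$ about $x$. So these cycles correspond to the three hexagons of $\mathcal H$ at a vertex. Any one or two of the three form a half-disc near $y$, and all three form a disc.
\end{proof}

\section{Several examples}
\label{sec:examples}

\subsection{$K_4$ lattice}\label{subsec:K4}
The standard realization of the $K_4$ lattice with unit edges has an ideal star at every vertex and contains no $6$-cycle \cite{Sunada}. Its non-adjacent vertices are at distance at least $\sqrt3$. If its part inside a large ball has $n$ vertices, then $\sum\delta(x)$ and $\sum|\Delta x|$ are $O(n^{2/3})$, while no vertex is $(3,\eta)$-hexagonal. So the exponent $3/2$ in Theorem \ref{Thm:faces} cannot be lowered.

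\subsection{Goldberg-Coxeter subdivisions of the dodecahedron}
The \emph{strain} of a set $Z$ of three vectors is
\[
\varrho(Z):=\min\Bigl\{1,\ \Bigl|\sum_{e\in Z}e\Bigr|+\sum_{e\in Z}\bigl||e|-1\bigr|\Bigr\},
\]
and $\varrho(Z):=1$ for sets of any other size.

Let $\mathcal I$ be the surface of the regular icosahedron with edge length $L=\sqrt3\,k$, and divide each face into $k^2$ equilateral triangles. The centers of these triangles are the $20k^2$ vertices of the fullerene $F_k=\GC_{k,0}(\text{dodecahedron})$ \cite{DD}. Away from the twelve corners, $F_k$ is intrinsically the hexagonal lattice with unit edges. The exponent $1/3$ below was predicted in \cite{WL}, and the rounding of the edges follows \cite{CM}.

\begin{Prop}\label{Prop:fullerene}
Let $1<r_2<\sqrt3$ and $0<\varrho_0<1$. There is a constant $C$ such that, for every $k$, one can delete at most $C$ vertices of $F_k$ and realize the rest in $\R^3$ so that
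\begin{enumerate}
\item[(i)] each $E_x$ is a subset of a triple of strain at most $\varrho_0$,
\item[(ii)] non-adjacent vertices are at distance at least $r_2$,
\item[(iii)] $\sum_x\varrho(E_x)^2\leq Ck^{1/3}$.
\end{enumerate}
\end{Prop}

\begin{proof}
Let $r(p)$ be the intrinsic distance from $p\in\mathcal I$ to the nearest corner. We delete the vertices with $r<D$, where $D$ is large and independent of $k$. We may assume $L\geq10D$, since otherwise all vertices can be deleted. We construct a smooth map $u\colon\{r\geq D/2\}\to\R^3$ and restrict it to the remaining vertices.

Near an edge of $\mathcal I$, use the flat coordinates $(s,y)$, where $s\in[0,L]$ runs along the edge. In suitable Cartesian coordinates the two adjacent faces are given by $(s,\,y\cos\alpha,\,-|y|\sin\alpha)$, where $0<\alpha<\pi/3$. Choose a smooth odd function $\vartheta$ with
\[
|\vartheta|\leq\frac\pi3,\qquad \vartheta(t)=-\alpha\quad(t\geq1),\qquad\int_0^1\cos\vartheta\,dt=\cos\alpha .
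\]
Such a function exists by the intermediate value theorem: a function which is mostly $0$ makes the integral too large, and one which is mostly $-\pi/3$ makes it too small. Then there is a plane curve $\sigma$ with $\sigma'=(\cos\vartheta,\sin\vartheta)$ and $\sigma(t)=(t\cos\alpha,-|t|\sin\alpha)$ for $|t|\geq1$. Put
\[
\beta(t):=\frac{t^2-|\sigma(t)|^2}{2},\qquad b(s):=\Bigl(\frac{s(L-s)}{L}\Bigr)^{2/3},
\]
and, with $t=y/b(s)$,
\[
u(s,y):=\bigl(s+bb'\beta(t),\ b\,\sigma(t)\bigr)\in\R\times\R^2 .
\]
This is the inclusion of $\mathcal I$ outside the \emph{ridge} $\{|y|\leq b(s)\}$. For large $D$ the thirty ridges are disjoint in $\{r\geq D/2\}$, so $u$ is well defined.

On a ridge, $r$ is comparable to $\min\{s,L-s\}$, $b$ is comparable to $r^{2/3}$, and $b^{(j)}=O(r^{2/3-j})$ for $j\leq3$. We compute
\[
\partial_su=\bigl(1+(bb')'\beta-b'^2t\beta',\ b'(\sigma-t\sigma')\bigr),\qquad
\partial_yu=(b'\beta',\ \sigma').
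\]
The terms of first order in $b'$ cancel in $\inner{\partial_su}{\partial_yu}$, because $\beta'=t-\inner{\sigma}{\sigma'}$. Hence
\begin{equation}\label{Eq:ridge}
|{}^tDu\,Du-I|+|D^2u|\leq Cr^{-2/3},\qquad|u(p)-p|\leq Cr^{2/3}.
\end{equation}
By Taylor's formula, the image of the star at a vertex $p$ has strain $O(r(p)^{-2/3})$, and the strain is zero unless $p$ is within distance $1$ of a ridge. This gives (i) for large $D$. There are $O(j^{2/3})$ such vertices with $j\leq r<j+1$. So the sum in (iii) is at most $C+C\sum_{j\leq L}j^{2/3}j^{-4/3}\leq Ck^{1/3}$.

For (ii), let $p,q$ be remaining vertices at intrinsic distance $\ell$. We claim that $|u(p)-u(q)|\geq c\ell$, with $c$ independent of $k$ and of large $D$. The inclusion of $\mathcal I$ is bi-Lipschitz with a constant independent of $k$. So if $\ell\geq C_1r(p)^{2/3}$ with $C_1$ large, the claim follows from the second estimate in \eqref{Eq:ridge} and $r(q)\leq r(p)+\ell$. Otherwise $q$ lies in the disc of radius $C_1r(p)^{2/3}$ about $p$. For large $D$ this disc is Euclidean and meets at most one ridge. If it meets none, $u$ is a congruence on it. If it meets one, the first two components of $u$ have Jacobian matrix
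\[
\operatorname{diag}(1,\cos\vartheta)+O(D^{-1/3}),
\]
whose symmetric part is at least $I/3$. This proves the claim.

Thus (ii) holds when $\ell\geq2/c$. For non-adjacent vertices with $\ell<2/c$ we have $\ell\geq\sqrt3$, and \eqref{Eq:ridge} gives $|u(p)-u(q)|\geq(1-CD^{-2/3})\ell\geq r_2$ for large $D$.
\end{proof}

\section{Crystallization}
\label{sec:crystal}

\subsection{Interatomic potentials}
Fix $1<r_1<r_2<\sqrt3$. A \emph{configuration} is a finite set $X\subset\R^3$ of atoms. Two atoms are \emph{bonded} if their distance is at most $r_1$. The energy of $X$ is
\[
\mathcal E(X):=\sum_{x\in X}W\bigl(\{y-x\mid y\in X,\ 0<|y-x|<r_2\}\bigr),
\]
where the \emph{site energy} $W$ assigns a value in $\R\cup\{+\infty\}$ to each finite set of nonzero vectors shorter than $r_2$.

\begin{Def}
A site energy $W$ is \emph{of $sp^2$ type} if there are $w_0\in\R$, $c,C>0$ and $0<\varrho_0<r_1-1$ such that
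\begin{enumerate}
\item[(W1)] $W(Z)\geq w_0+c\,\varrho(\{z\in Z\mid|z|\leq r_1\})^2$ for every $Z$,
\item[(W2)] $W(Z)\leq w_0+C\varrho(Z)^2$ if $Z$ is a subset of a triple of strain at most $\varrho_0$.
\end{enumerate}
\end{Def}

In other words, the ideal stars of unit length are nondegenerate minima of $W$. Both graphene and the $K_4$ lattice then have the least possible energy $w_0$ at every atom.

The standard example is the sum of a pair term and an angular term. Let $\chi$ be a cutoff function with values in $[0,1]$, equal to $1$ on $[0,r_1]$ and to $0$ on $[r_2,\infty)$. Let $v$ be a pair potential with $v(r)\geq-1+c(r-1)^2$ on $(0,r_2)$ and $v(r)\leq-1+C(r-1)^2$ near $r=1$, such as a normalized Morse or Lennard-Jones potential. Set
\begin{equation}\label{Eq:SW}
W(Z)=\frac12\sum_{z\in Z}\chi(|z|)v(|z|)+\nu\sum_{\{z,z'\}\subseteq Z}\chi(|z|)\chi(|z'|)\bigl(\cos\angle(z,z')+a\bigr)^2,
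\end{equation}
where the second sum is over pairs of distinct elements. The case $a=1$, with preferred angle $180^\circ$, is of the Brenner-like form studied in the plane in \cite{FES}.

\begin{Prop}\label{Prop:potential}
The site energy \eqref{Eq:SW} is of $sp^2$ type if $1/2<a\leq1$ and
\[
\frac1{6a^2-2a-1/6}<\nu<\frac1{6(a-1/2)^2}.
\]
This interval is never empty. For $a=1$ it is $6/23<\nu<2/3$.
\end{Prop}

\begin{proof}
Put $w_0=-\frac32+3\nu(a-\frac12)^2$. For a family $Y$ of $m$ unit vectors $u_i$, let
\[
F(Y):=-\frac m2+\nu\sum_{i<j}(\inner{u_i}{u_j}+a)^2 .
\]
If $m\leq2$, then $F\geq-1>w_0$ by the upper bound on $\nu$. If $m=3$, then
\begin{equation}\label{Eq:three}
F(Y)-w_0=\nu\sum_{i<j}\bigl(\inner{u_i}{u_j}+\tfrac12\bigr)^2+\nu\bigl(a-\tfrac12\bigr)|u_1+u_2+u_3|^2 .
\end{equation}
For $m\geq4$ we use
\[
\sum_{i,j}(\inner{u_i}{u_j}+a)^2=\Bigl|\sum u_i\otimes u_i\Bigr|^2+2a\Bigl|\sum u_i\Bigr|^2+a^2m^2\geq\bigl(a^2+\tfrac13\bigr)m^2 .
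\]
It gives $F\geq q(m):=-\frac m2+\frac\nu2\{(a^2+\frac13)m^2-(1+a)^2m\}$. The lower bound on $\nu$ says exactly that $q(4)>w_0$. It also implies $q(5)-q(4)=\nu(4a^2-a+1)-\frac12>0$. Since $q$ is convex, we conclude that $F\geq w_0+c$ whenever $m\neq3$.

Now select each $z\in Z$ independently with probability $\chi(|z|)$, and let $Y$ be the family of selected directions. Then
\[
W(Z)-w_0=\mathbb E\bigl[F(Y)-w_0\bigr]+\frac12\sum_{z\in Z}\chi(|z|)\bigl(v(|z|)+1\bigr),
\]
and every term on the right is nonnegative. If $\sum_{|z|>r_1}\chi(|z|)\geq1/2$, the last sum is at least $c$. Otherwise, with probability at least $1/2$, the selected vectors are exactly those with $|z|\leq r_1$. Then the bounds on $F$ and $v$ give (W1). Finally (W2) follows from \eqref{Eq:three} and Lemma \ref{Lem:star} (i), since $W$ is bounded on subsets of triples of small strain.
\end{proof}

\subsection{Ground states}
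Let $\mathcal E_n$ be the infimum of the energy over configurations of $n$ atoms. We call $X$ a \emph{ground state} if $\mathcal E(X)\leq\mathcal E_n+1$. This includes all minimizers. From here to the end of the section, constants depend only on $W$, $r_1$ and $r_2$.

\begin{Thm}\label{Thm:main}
Let $W$ be of $sp^2$ type. Then
\[
nw_0\leq\mathcal E_n\leq nw_0+Cn^{1/6},
\]
and every ground state $X$ of $n$ atoms has the following properties.
\begin{enumerate}
\item[(i)] All but $Cn^{1/6}$ atoms have exactly three bonds.
\item[(ii)] Let $R\geq1$ and $0<\eta\leq1/10$. For all but $CR^5\eta^{-1}n^{7/8}$ atoms $x$, the ball of radius $R$ about $x$ in the bond graph is isomorphic to a ball in a planar hexagonal lattice with unit edges, by a map which moves each atom by at most $\eta$.
\item[(iii)] $\diam X\geq cn^{5/12}$ if $n$ is large.
\end{enumerate}
More generally, for any configuration with $\mathcal E(X)=nw_0+\mathcal E'$, the number of exceptions in {\upshape(ii)} is at most $CR^5\eta^{-1}(1+n\mathcal E')^{3/4}$.
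\end{Thm}

\begin{proof}
The lower bound on $\mathcal E_n$ follows from (W1). By Lagrange's four-square theorem, $n=20(k_1^2+\dots+k_4^2)+n_0$ with $0\leq n_0<20$. For each $k_i\neq0$ take the realization of $F_{k_i}$ from Proposition \ref{Prop:fullerene}, and place these far apart. The deleted vertices and the $n_0$ remaining atoms are bounded in number; we place them as isolated atoms. By (W2) the energy is at most $nw_0+Cn^{1/6}$.

Let $X$ be any configuration with $\mathcal E(X)=nw_0+\mathcal E'$. Write $\varrho(x)$ for the strain of the set of bonds at $x$. By (W1) and the Cauchy-Schwarz inequality,
\[
\sum_x\varrho(x)^2\leq C\mathcal E',\qquad T:=\sum_x\varrho(x)\leq C(n\mathcal E')^{1/2}.
\]
For a ground state, $\mathcal E'\leq Cn^{1/6}$. This gives (i), and also $T\leq Cn^{7/12}$.

Call $x$ \emph{regular} if $\varrho(x)\leq1/10$. There are at most $10T$ irregular atoms. A regular atom is at distance at least $9/10$ from every other atom, since a closer atom would be bonded to it by too short a bond. Hence the bond graph induces a $2$-graph $X'$ on the regular atoms. For the same reason, any atom is bonded to at most $C$ regular atoms. So at most $CT$ vertices of $X'$ have lost a bond. At the other vertices $|\Delta x|\leq\delta(x)\leq\varrho(x)$. Therefore, in $X'$,
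\begin{equation}\label{Eq:T}
\sum\delta(x)+\sum|\Delta x|\leq CT .
\end{equation}

By Theorem \ref{Thm:faces}, all but $CR^5\eta^{-1}(1+T)^{3/2}$ atoms are $(R+1,\eta/2)$-hexagonal vertices of $X'$. The atoms within distance $R$ of such a vertex $x$ have all their bonds in $X'$. So the ball of radius $R$ about $x$ is the same in $X'$ and in the bond graph. Dilating the lattice $\mathcal H$ about $x$ to unit edge length moves the vertices of this ball by at most $R\varrho(x)$. This exceeds $\eta/2$ for at most $2RT/\eta$ atoms. This proves the last assertion of the theorem, and with it (ii).

Finally, for a fixed atom $x_0$, summation by parts in $X'$ and \eqref{Eq:T} give
\[
c(n-CT)\leq\sum_e|e|^2=-\sum_x\inner{x-x_0}{\Delta x}\leq CT\diam X .
\]
Since $T\leq Cn^{7/12}$, this proves (iii).
\end{proof}

By Corollary \ref{Cor:surface}, all but $O(n^{7/8})$ atoms of a ground state are interior vertices of a surface tiled by hexagons. Part (ii) remains meaningful for radii up to $o(n^{1/40})$. Part (iii) should be compared with the diameter $O(n^{1/3})$ of a ball of the $K_4$ lattice.

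\begin{Rem}
The theorem does not determine the shape or the genus of a ground state. We do not expect the exponents $1/6$ and $7/8$ to be optimal; see \cite{Confinement} for recent work on the corresponding continuum problem. Any better bound on $\mathcal E_n$ improves (i)--(iii) by the same proof.

The nondegeneracy in (W1) is essential to our argument. If the angular term has a smooth minimum exactly at $120^\circ$, as is allowed in \cite{MS}, then moving an atom out of the plane of its neighbors costs energy only to fourth order. That borderline case, $a=1/2$ in \eqref{Eq:SW}, is not covered. We have also not checked (W1) for the fitted parameters of \cite{Tersoff,Brenner}.
\end{Rem}

\section{Convergence to minimal surfaces}
\label{sec:limit}

Let $\Omega\subseteq\R^3$ be open and let $\varepsilon_k\to0$. Let $X_k$ be graphs in $\R^3$ whose dilations $\varepsilon_k^{-1}X_k$ are $\kappa$-graphs. We compute $\Delta x$ in $X_k$ itself. The defect $\delta_k(x)$ and the property of being hexagonal refer to the dilated graph. With $[x]$ the unit mass at $x$, set
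\[
\mu_k:=\frac{\sqrt3}{4}\sum_x\Bigl(\sum_{e\in E_x}|e|^2\Bigr)[x],\qquad\lambda_k:=\sum_x|\Delta x|\,[x].
\]
The measure $\mu_k$ is the Dirichlet energy, normalized so that a regular hexagonal lattice of any edge length has unit mass per unit area.

\begin{Thm}\label{Thm:limit}
Assume that for every compact set $K\subset\Omega$,
\[
\sup_k\varepsilon_k^2\,\#(X_k\cap K)<\infty,\qquad\sup_k\lambda_k(K)<\infty,\qquad\varepsilon_k^2\sum_{x\in K}\delta_k(x)\to0 .
\]
Then a subsequence of $\mu_k$ converges to the weight of an integral varifold $V$ in $\Omega$, and
\begin{equation}\label{Eq:variation}
\delta V(\varphi)=-\lim_{k\to\infty}\sqrt3\sum_x\inner{\Delta x}{\varphi(x)}.
\end{equation}
In particular, if the graphs $X_k$ are harmonic in $\Omega$, then $V$ is stationary, and an open dense subset of its support is a smooth minimal surface.
\end{Thm}

The statement is local, so it applies to periodic graphs. The $K_4$ lattice shows that the first assumption cannot be dropped. The blow-up in Step 3 below follows the scheme of Allard's integral compactness theorem \cite{Allard}.

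\begin{proof}
\emph{Step 1: the limit.} At a vertex with $\delta_k(x)\leq s_0$, let $P_x$ be the plane of an ideal star given by Lemma \ref{Lem:star}. Then
\begin{equation}\label{Eq:iso}
\frac{\sqrt3}{2}\sum_{e\in E_x}e\otimes e=\mu_k(\{x\})\,P_x+O(\varepsilon_k^2\delta_k(x)).
\end{equation}
The other vertices carry a locally vanishing mass. Let $V_k$ be the sum of the masses $\mu_k(\{x\})$ placed at $(x,P_x)$. After passing to a subsequence, $V_k\to V$, $\mu_k\to\mu$ and $\lambda_k\to\lambda$, where $\mu$ is the weight of $V$. For smooth $\varphi$ with compact support, summation by parts gives
\[
\sum_x\inner{\Delta x}{\varphi(x)}=-\frac12\sum_x\sum_{e\in E_x}\inner{e}{D\varphi(x)e}+O(\varepsilon_k).
\]
With \eqref{Eq:iso} this proves \eqref{Eq:variation}. In particular $\delta V$ is a Radon measure.

\emph{Step 2: faces and rectifiability.} Let $B_r\subset B_{2r}$ be concentric balls with $\overline B_{2r}\subset\Omega$. By averaging, some concentric sphere with radius in $(5r/4,3r/2)$ is crossed by at most $C\mu_k(B_{2r})/(\varepsilon_kr)$ edges. Consider the subgraph induced inside this sphere, dilated by $\varepsilon_k^{-1}$. It satisfies
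\[
\sum|\Delta x|\leq\frac{C}{\varepsilon_k}\Bigl(\frac{\mu_k(B_{2r})}{r}+\lambda_k(B_{2r})\Bigr),\qquad\sum\delta(x)=o(\varepsilon_k^{-2}).
\]
Theorem \ref{Thm:faces} then shows that, for fixed $R$ and $\eta$,
\begin{equation}\label{Eq:most}
\text{all but $o(\varepsilon_k^{-2})$ vertices in a compact set are $(R,\eta)$-hexagonal.}
\end{equation}
Corollary \ref{Cor:iso} gives, in the limit,
\begin{equation}\label{Eq:density}
\mu(B_r)\leq C\Bigl(\frac{\mu(\overline B_{2r})}{r}+\lambda(\overline B_{2r})\Bigr)^2 .
\end{equation}
By differentiation of measures, at $\mu$-almost every center we have $\lambda(\overline B_r)=O(\mu(\overline B_r))$ as $r\to0$, and $\liminf r^{-3}\mu(B_r)>0$. The latter implies that $\mu(B_{4r})\leq100\mu(B_r)$ for arbitrarily small $r$. For these radii \eqref{Eq:density} yields $\mu(B_r)\geq cr^2$. So $V$ is rectifiable by Fact \ref{Fact:Allard}.

\emph{Step 3: integrality.} Take a point at which the blow-ups of $V$ converge to a plane $P$ with multiplicity $\theta$, and at which $\lambda(B_r)=O(r^2)$. Almost every point has these properties. Under dilation by $1/r$, the mass of $\lambda$ is divided by $r$. So a diagonal sequence of dilations satisfies the assumptions of the theorem in $\R^3$, and in addition
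\[
\lambda_k\to0,\qquad V_k\to\text{the plane $P$ with multiplicity $\theta$}.
\]
We write $z=(\bar z,z_3)\in\R^2\times\R$, with $P=\{z_3=0\}$. We must show that $\theta$ is an integer.

Call a vertex of $K=\{|\bar z|\leq3,\ |z_3|\leq3\}$ \emph{$R$-good} if $\delta_k(x)\leq s_0$, $|P_x-P|\leq1/R$, $|x_3|\leq1/2$, and $x$ is $(R^2,1/R)$-hexagonal. For fixed $R$, only $o(\varepsilon_k^{-2})$ vertices of $K$ fail to be $R$-good, by \eqref{Eq:most} and the convergence of $V_k$. Choose integers $R_k\to\infty$ so slowly that $R_k^2\varepsilon_k\to0$ and that only $o(R_k^{-2}\varepsilon_k^{-2})$ vertices of $K$ fail to be $R_k$-good.

Let $m_k$ be a standard mollifier on $\R^2$ of radius $h_k=R_k\varepsilon_k$. Let $\zeta\geq0$ be a smooth function, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. For $y\in\R^2$ with $|y|<2$, define
\[
A_k(y):=\sqrt3\sum_e\bar e\otimes\bar e\int_0^1\zeta(z_3)\,m_k(y-\bar z)\,dt,\qquad z=o(e)+te .
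\]
This field has three properties.

(a) $\Div A_k\to0$ in $L^1$. Indeed, as in \eqref{Eq:div}, the divergence consists of terms containing $\Delta x$ and terms containing $\zeta'$. The former are controlled by $\lambda_k(K)$. The latter involve only edges meeting $1\leq|z_3|\leq2$, whose energy tends to zero.

(b) With $a_k=\frac12\operatorname{tr}A_k$, we have $A_k-a_kI\to0$ in $L^1$ and $a_k\to\theta$ weakly as measures. To see this, divide the term of each edge equally between its ends, and replace $z$ by that end. This changes $A_k$ by $O(1/R_k)$ in $L^1$. Then apply \eqref{Eq:iso} and the convergence of $V_k$.

(c) Outside a set of $y$ of area $o(1)$, we have $A_k(y)=N_k(y)(I+o(1))$ uniformly, with an integer $N_k(y)$. We exclude those $y$ within $2h_k$ of the projection of a vertex of $K$ which is not $R_k$-good; by the choice of $R_k$ their area is $o(1)$. For any other $y$, consider the subgraph induced on the vertices of $K$ with $|\bar x-y|\leq2h_k$. It contains all edges which contribute to $A_k(y)$. Take a component containing such an edge. An end of that edge is $R_k$-good, so it is the center of a nearly horizontal hexagonal patch which extends far beyond this disc. The component lies in the patch, and it contains all edges of the patch whose projections come within $h_k$ of $y$. Its contribution is therefore, up to an error $O(1/R_k)$, a Riemann sum for $I\int m_k=I$. Let $N_k(y)$ be the number of these components.

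By (b), $\sqrt{\det A_k}-a_k\to0$ in $L^1$, so $\sqrt{\det A_k}\to\theta$ weakly. Let $0<\tau<1$, and let $\xi$ be a smooth, radially nonincreasing cutoff function, equal to $1$ on the unit disc and supported in the disc of radius $1+\tau$. Apply Fact \ref{Fact:Serre} to $\xi A_k$, with its sharp constant. By (a) and (b),
\[
\limsup_{k\to\infty}\int\xi^2\det A_k\leq\frac{\theta^2}{4\pi}\Bigl(\int|\nabla\xi|\Bigr)^2\leq\pi\theta^2(1+\tau)^2 .
\]
Expanding the square and using the weak convergence, we obtain
\[
\limsup_{k\to\infty}\int\xi^2\bigl(\sqrt{\det A_k}-\theta\bigr)^2\leq\pi\theta^2(1+\tau)^2-\theta^2\int\xi^2\leq\pi\theta^2(2\tau+\tau^2).
\]
Since $\tau$ is arbitrary, $\sqrt{\det A_k}\to\theta$ in $L^2$ on the unit disc. By (c), $N_k\to\theta$ in measure, so $\theta$ is an integer. The last assertion of the theorem follows from \eqref{Eq:variation} and Fact \ref{Fact:Allard}.
\end{proof}

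\end{document}
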